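\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Hc}{\mathsf H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\toba}{\mathfrak B}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\uno}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\id}{\operatorname{id}}

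\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{stepa}{Step}
\newtheorem{stepb}{Step}
\newtheorem{stepc}{Step}

\begin{document}

\title[Pointed Hopf algebras over Noetherian rings]{The cohomology of finite pointed Hopf algebras over Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d$ there is an integer $N$ such that Hopf algebras of rank $d$ with pointed fibres, over any Noetherian ring in which $N$ is invertible, have finitely generated cohomology. Hence the Etingof--Ostrik conjecture holds for pointed Hopf algebras of dimension $d$, with arbitrary group of group-likes, in all but finitely many positive characteristics. The cohomology of the Drinfeld double is even and flat over the base. No classification of Nichols algebras is used.
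\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The paper \cite{ACG} is part of a programme to describe the finite-dimensional pointed Hopf algebras with non-abelian group. It leaves a table of conjugacy classes for which its criteria cannot tell whether a finite-dimensional Nichols algebra exists. Such classes also obstruct structural theorems, since these are usually proved by going through a classification. We treat one structural problem without any classification, and in positive and mixed characteristic, where none is in sight.

Let $R$ be a commutative Noetherian ring and $A$ a Hopf algebra over $R$ that is finitely generated projective as a module. We say that $A$ has \emph{finitely generated cohomology} (fgc) if $H^*(A,R)=\Ext^*_A(R,R)$ is a finitely generated $R$-algebra and $H^*(A,M)$ is a finitely generated module over it for every finitely generated $A$-module $M$. Over a field, this is predicted by \cite[Conjecture 2.18]{EO}. We prove the following.

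\begin{theorem}\label{th:main}
For every $d\ge1$ there is an integer $N\geq 1$ with the following property. Let $R$ be a commutative Noetherian ring in which $N$ is invertible, and $H$ a Hopf algebra over $R$, projective of rank $d$, whose geometric fibres are pointed.
\begin{enumerate}
\item[(a)] $H$, its dual $H^*$ and its Drinfeld double $D(H)$ have fgc.
\item[(b)] $H^i(D(H),R)$ vanishes for odd $i$. For even $i$ it is a projective $R$-module, and its formation commutes with base change. The cohomology rings of the fibres of $D(H)$ are Cohen--Macaulay.
\end{enumerate}
\end{theorem}

Thus $R$ may be any field whose characteristic does not divide $N$, or the ring of integers of a number field with $N$ inverted. The closest published results known to us are listed in Table I.

\begin{center}
\begin{tabular}{|c|c|c|}
\multicolumn{3}{c}{Table I}\\
\hline Base & Hopf algebra & Reference\\ \hline
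any field & cocommutative & \cite{FS}\\ \hline
Noetherian ring & cocommutative & \cite{vdK}\\ \hline
$\C$ & pointed, abelian group & \cite{MPSW,AAPW}\\ \hline
characteristic $0$ & Fomin--Kirillov, $3$ generators & \cite{SV}\\ \hline
characteristic $p$ & particular pointed families & \cite{NWW,AN}\\ \hline
\end{tabular}
\end{center}

The general conjecture is discussed in \cite{Be}. Finite generation over rings is a hypothesis in \cite{Mag}, and generation in degree one in large characteristic is studied in \cite{X}. For recent progress on the classification itself see \cite{AHV,AAHLRV}.

Theorem \ref{th:main} falls short of the conjecture for pointed Hopf algebras. We do not compute $N$, and we prove nothing at the primes dividing it. Nor do we decide which classes in \cite{ACG} collapse.

Finite generation alone is not known to pass from the fibres of a family to the family. In Section \ref{sec:prelim} we introduce a stronger condition, type E, which is open on the base and does pass to the family. In Section \ref{sec:koszul} we give a criterion for type E that is valid in every characteristic other than $2$. In Section \ref{sec:doubles} we check the criterion for doubles of complex Nichols algebras. For this we use the perverse sheaves of Kapranov and Schechtman \cite{KS}, who proposed a version for Yetter--Drinfeld modules in their introduction; the model is \cite{BFS}. The passage from purity to Koszulity follows \cite{BGS}. Purity was applied to the cohomology of Nichols algebras in \cite{Ch}.

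\subsection*{Notation}
The fibre of $A$ at $\p\in\Spec R$ is $A\otimes_R\kappa(\p)$. In a triangulated category, $\Hom^*(X,Y)=\bigoplus_i\Hom(X,Y[i])$. For a graded module $M$, we write $M\langle c\rangle$ for $M$ with all degrees raised by $c$.

\section{Preliminaries on cohomology}\label{sec:prelim}

\subsection{Koszul objects}
Let $R$ and $A$ be as above. Let $\zeta=(\zeta_1,\dots,\zeta_r)$ be classes in $H^*(A,R)$ of positive even degrees $d_j$. Each $\zeta_j$ acts on the derived category of $A$ by $\zeta_j\otimes\id$, and this action commutes with all morphisms. Put $K_0=R$ and define $K_j$ by the triangle
\[
K_j\longrightarrow K_{j-1}\xrightarrow{\ \zeta_j\ }K_{j-1}[d_j].
\]
The object $K(\zeta)=K_r$ is the tensor product of the $K(\zeta_j)$. It is represented by a bounded complex of finitely generated $A$-modules that are projective over $R$, and it commutes with base change. For every $M$ there are exact sequences
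\begin{equation}\label{eq:koszul}
0\to \Ext^*(K_{j-1},M)/\zeta_j\to\Ext^*(K_j,M)\to\ker\zeta_j\to0,
\end{equation}
where the kernel is taken on $\Ext^*(K_{j-1},M)$. The first map preserves the degree and the second changes its parity.

\begin{lemma}\label{lem:koszul-object}
Assume that $K(\zeta)$ is a perfect complex of $A$-modules.
\begin{enumerate}
\item[(a)] $H^*(A,M)$ is finite over $R[\zeta]$ for every finitely generated $M$. Hence $A$ has fgc.
\item[(b)] If $R$ is a field and $\Ext^*(K(\zeta),R)$ is even, then $H^*(A,R)$ is even and $\zeta$ is a regular sequence in it.
\end{enumerate}
\end{lemma}

\begin{proof}
The $R$-module $\Ext^*(K_r,M)$ is finitely generated. Both claims follow by descending induction on $j$, from \eqref{eq:koszul} and the graded Nakayama lemma.
\end{proof}

\begin{definition}
A finite-dimensional Hopf algebra $A$ over a field $k$ is \emph{of type E} if it has fgc and $H^*(A,k)$ is even and Cohen--Macaulay.
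\end{definition}

\begin{remark}\label{rem:typeE}
$A$ is of type E if and only if there is $\zeta$ such that $K(\zeta)$ is perfect and $\Ext^*(K(\zeta),k)$ is even. One implication is Lemma \ref{lem:koszul-object}. For the other, let $\zeta$ be a homogeneous system of parameters. Then $\Ext^*(K(\zeta),M)$ is finite over $k[\zeta]$ and killed by a power of each $\zeta_j$. So it is finite-dimensional for all simple $M$, and $K(\zeta)$ is perfect. Also $\Ext^*(K(\zeta),k)=H^*(A,k)/(\zeta)$ is even.

It follows that type E is preserved by extension of the field. It descends as well, by faithful flatness.
\end{remark}

\subsection{Families}

\begin{lemma}\label{lem:open}
The set of $\p\in\Spec R$ at which the fibre of $A$ is of type E is open. If it is all of $\Spec R$, then $A$ has fgc, and $H^*(A,R)$ is even, is projective over $R$ and commutes with base change.
\end{lemma}

\begin{proof}
Let the fibre at $\p$ be of type E. Over $R_\p$, the bar complex that computes $H^*(A,R)$ consists of finite free modules. It is the direct sum of a contractible complex and a minimal one. The ranks of the minimal complex are the Betti numbers of the fibre, so it is even and has zero differential. Thus $H^*(A,R)_\p$ is even and free, and commutes with base change.

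In particular we may choose $\zeta$ in $H^*(A,R)$ mapping to a homogeneous system of parameters of the fibre. A high syzygy of $K(\zeta)$ is projective over $R$, and its fibre at $\p$ is a projective module. By the fibrewise criterion for flatness, it is projective over $A$ in a neighbourhood of $\p$. There $K(\zeta)$ is perfect, so $\RHom_A(K(\zeta),R)$ is a perfect complex of $R$-modules that commutes with base change. Its fibres have no odd cohomology near $\p$, by semicontinuity. Openness now follows from Remark \ref{rem:typeE}.

If all fibres are of type E, cover $\Spec R$ by finitely many such neighbourhoods and concatenate the sequences $\zeta$. The resulting Koszul object is locally perfect, hence perfect, and Lemma \ref{lem:koszul-object} applies.
\end{proof}

The next observation is well known, cf. \cite{NP}.

\begin{lemma}\label{lem:double}
If $D(H)$ has fgc, then so do $H$ and $H^*$.
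\end{lemma}

\begin{proof}
The double $D$ is finitely generated projective over $H$. Hence $H^*(H,M)\simeq H^*(D,\Hom_H(D,M))$, where $H^*(D,R)$ acts on the left side through restriction. So every $H^*(H,M)$, including $H^*(H,R)$, is finite over the image of $H^*(D,R)$. The same argument applies to $H^*$.
\end{proof}

\section{A criterion for type E}\label{sec:koszul}

In this section $k$ is an algebraically closed field of any characteristic.

\begin{theorem}\label{th:criterion}
Let $D$ be a finite-dimensional quasitriangular Hopf algebra over $k$ whose basic algebra admits a Koszul grading. Then $D$ has fgc. If $\operatorname{char}k\ne2$, it is of type E.
\end{theorem}

\subsection{The Yoneda algebra}
Let $S$ be the direct sum of the simple $D$-modules, each taken once. Put $E=\Ext^*_D(S,S)$ and $\m=E_{>0}$. Let $e\in E_0$ be the idempotent of the trivial module, so that $\Hc=eEe=H^*(D,k)$. The map $\zeta\mapsto\zeta\otimes\id_S$ embeds $\Hc^{\rm ev}$ in the centre of $E$. Modules over $E$ are right modules.

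By Koszul duality \cite{BGS}, $E$ is generated by $E_1$ over $E_0$. Since $D$ is finite-dimensional, $E_0$ has a finite resolution by finitely generated projective modules on either side, and $E$ has finite global dimension.

The following argument is modelled on Regev's codimension method.

\begin{lemma}\label{lem:PI}
$E$ satisfies a polynomial identity.
\end{lemma}

\begin{proof}
We have $E\simeq H^*(D,A)$ for the module algebra $A=S\otimes S^*$. Let $\mu:A^{\otimes n}\to A$ be the product. For $\sigma\in\mathbb S_n$, a braid lifting $\sigma$ gives an automorphism $c_\sigma$ of $A^{\otimes n}$. By naturality of the braiding, homogeneous $f_i\in E$ satisfy
\[
f_{\sigma(1)}\cdots f_{\sigma(n)}=\epsilon(\sigma,\pi)\,(\mu c_\sigma)_*(f_1\otimes\dots\otimes f_n),
\]
where the sign depends only on $\sigma$ and the vector $\pi$ of parities of the $f_i$. Take $n$ with $n!>2^n(\dim A)^{n+1}$. Then there is a non-zero family $(a_\sigma)$ such that $\sum_\sigma a_\sigma\epsilon(\sigma,\pi)\mu c_\sigma=0$ for all $\pi$. So $\sum_\sigma a_\sigma x_{\sigma(1)}\cdots x_{\sigma(n)}$ is an identity of $E$.
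\end{proof}

We use two classical facts on finitely generated PI algebras, see \cite{Ro}. First, their simple modules are finite-dimensional (Amitsur--Procesi). Second, Shirshov's height theorem gives homogeneous $w_1,\dots,w_s\in\m$ such that
\begin{equation}\label{eq:shirshov}
\m\text{ is spanned by products of boundedly many powers of the }w_i.
\end{equation}

\subsection{Complexes of injectives}
Let $\Tc$ be the homotopy category of complexes of injective $D$-modules. Injective resolutions identify $D^b(D\text{-mod})$ with the compact objects of $\Tc$, which generate $\Tc$ \cite{Kr}. The tensor product of complexes makes $\Tc$ a tensor triangulated category extending $D^b(D\text{-mod})$; see \cite[\S5]{BK}, where only the Hopf structure of a group algebra is used.

By Koszulity, the dg algebra $\RHom_D(S,S)$ is formal. By \cite{Ke}, $\Tc$ is therefore equivalent to the derived category of dg modules over $E$ with zero differential. The cohomology of the dg module attached to $W\in\Tc$ is
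\[
h(W)=\Hom^*(S,W).
\]
We view graded $E$-modules as objects of $\Tc$, and also bounded complexes of them, by totalization.

The module $E_0$ corresponds to the injective hull of $S$, placed in degree $0$. This is seen on a minimal complex, whose terms have socles $h^i(W)$. Since injective $D$-modules are projective, we obtain
\begin{equation}\label{eq:two-sided}
\dim\Hom^*(E_0,W)=\sum_i\operatorname{length}H^i(W)=\dim\Hom^*(W,E_0).
\end{equation}
We call $W$ \emph{acyclic} if it is exact as a complex of $D$-modules, that is, if these numbers vanish.

A graded $E$-module is \emph{torsion} if each element is killed by a power of $\m$. For a graded module $M$, define a triangle in the derived category of graded $E$-modules by
\[
\Gamma M\to M\to LM,\qquad \Gamma M=\operatorname{hocolim}_n\RHom_E(E/\m^n,M).
\]
The complex $\Gamma M$ is bounded and has torsion cohomology, so it lies in the localizing subcategory generated by the shifts of $E_0$.

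For $p>0$, the space $\Tor_p^E(E_0,E/\m^n)$ is finite-dimensional and lives in degrees $\geq n$. So these spaces form a pro-zero system, and $\RHom_E(E_0,LM)=0$. Hence $LM$ is acyclic. It also follows that $\Gamma M=0$ if $M$ is acyclic, and $\Gamma M=M$ if $M$ is torsion.

Let $\Wc$ be the class of $W\in\Tc$ with $\sup_i\dim h^i(W)<\infty$. It is closed under cones and summands. By adjunction and d\'evissage, it is closed under tensoring with finite-dimensional modules.

\begin{lemma}\label{lem:telescope}
For $W\in\Wc$ there is a morphism $W\to U$, with $U\in\Wc$ acyclic, such that the kernel of $h(W)\to h(U)$ is torsion.
\end{lemma}

\begin{proof}
Let $w$ be one of the $w_i$, of degree $m>0$. Let $T_w$ be the homotopy colimit of $S^*\to S^*[m]\to S^*[2m]\to\cdots$ along the transpose of $w$. It is acyclic because $m>0$, hence so is $W\otimes T_w$. Moreover $W\otimes T_w\in\Wc$, since a colimit of vector spaces of bounded dimension obeys the same bound.

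The map $\pi:W\otimes S^*\to W\otimes T_w$ is adjoint to a map
\[
\eta_w:W\to U_w:=W\otimes T_w\otimes S^{**}.
\]
Let $v\in h(W)$ be homogeneous with $\eta_wv=0$. Then $\pi\circ(v\otimes S^*)=0$. Composing with the coevaluation, we see that $v$ dies under
\[
h(W)=\Hom^*(k,W\otimes S^*)\to\Hom^*(k,W\otimes T_w)=\operatorname{colim}(h(W),\cdot\,w).
\]
So $v$ is killed by a power of $w$.

Take $U=\bigoplus_iU_{w_i}$. The kernel is a submodule on which every $w_i$ acts locally nilpotently. By \eqref{eq:shirshov}, each of its elements generates a finite-dimensional module. So the kernel is torsion.
\end{proof}

\subsection{Periodic modules}
A \emph{periodic module} is a graded $E[t^{\pm1}]$-module with finite-dimensional components, where $t$ is central of degree $2$. Periodic modules have finite length. A simple one is \emph{trivial} if $\m$ kills it; otherwise it has no torsion.

\begin{prop}\label{prop:acyclic}
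Every non-trivial simple periodic module $M$ is acyclic.
\end{prop}

\begin{proof}
\begin{stepa} $LM\in\Wc$.\end{stepa}
Let $I^\bullet$ be a minimal injective resolution of $LM$ by graded modules. It is bounded, say with $\ell$ terms. These have no torsion, because $\Hom_E(E_0,I^p)=\Ext^p_E(E_0,LM)=0$. For an injective graded module $I$ we have $\Hom_\Tc(W,I)=\Hom_E(h(W),I)$. Hence a morphism whose image under $h$ is torsion induces zero on each $\Hom^*(-,I^p)$. A composite of $\ell$ such morphisms therefore induces zero on $\Hom(-,LM)$.

Put $W_0=M$, and let $W_{j+1}$ be the fibre of the map $W_j\to U_j$ given by Lemma \ref{lem:telescope}. Each $W_{j+1}\to W_j$ has torsion image. So the composite $W_\ell\to M\to LM$ vanishes, and $M\to LM$ factors through the cone $U$ of $W_\ell\to M$. This cone is acyclic and lies in $\Wc$.

Now $\Hom^*(\Gamma M,-)$ vanishes on acyclic objects. Hence $M\to U$ factors through $LM$, and the composite $LM\to U\to LM$ is the identity. So $LM$ is a summand of $U$.

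\begin{stepa} $\Gamma M=0$.\end{stepa}
By Step 1, the cohomology modules of $\Gamma M$ have finite-dimensional components. They are periodic and torsion, so they are killed by a power of $\m$. Thus $\Gamma M$ is a finite extension of modules that are killed by $\m$ and have finite-dimensional components. Each of these is a product of shifts of summands of $E_0$.

By \eqref{eq:two-sided}, $\Hom^*(LM,\Gamma M)=0$. Therefore $M\simeq\Gamma M\oplus LM$ in $\Tc$. The torsion module $h(\Gamma M)$ is then a summand of $M$, so it is zero.
\end{proof}

\begin{cor}\label{cor:no-trivial}
If $W$ is acyclic and $h(W)$ is periodic, then $h(W)$ has no trivial composition factor.
\end{cor}

\begin{proof}
For $M$ simple periodic, $\Gamma M$ is $M$ if $M$ is trivial and $0$ otherwise. So on periodic modules $H^p\Gamma=0$ for $p>0$, and $H^0\Gamma$ is exact. Consider the spectral sequences
\[
\Ext^p_E(E/\m^n,h(W))\Longrightarrow\Hom^*(E/\m^n,W)=0.
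\]
They have boundedly many columns and are natural in $n$. In the colimit only the column $p=0$ remains. Hence $H^0\Gamma h(W)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:criterion}}

\begin{stepb} $\overline E=E/\Hc^{\rm ev}_{>0}E$ is finite-dimensional.\end{stepb}
Suppose not. By \eqref{eq:shirshov}, some $w_i$ is not nilpotent in the graded algebra $\overline E$. Then $1-w_i$ is not invertible, so some simple $\overline E$-module $V$ has $V\m=V$. As $\dim V<\infty$, the graded module $V[x^{\pm1}]$, with $\deg x=1$ and $t=x^2$, is periodic. It has a non-trivial simple subquotient $M$, which is killed by $\Hc^{\rm ev}_{>0}$.

By Proposition \ref{prop:acyclic}, $W=M\otimes S^*$ is acyclic. The module $h(W)$ is periodic, and $h(W)e=\Hom^*(k,W)=M\ne0$. Choose a composition factor $M'$ of $h(W)$ with $M'e\neq0$. It is non-trivial by Corollary \ref{cor:no-trivial}.

Every homogeneous element of $\Hc^{\rm ev}_{>0}$ is nilpotent on $h(W)=\Hom^*(S\otimes S,M)$, by d\'evissage in $S\otimes S$. Hence every homogeneous element of $\Hc_{>0}$ is nilpotent on the simple periodic $\Hc$-module $M'e$. Since $\Hc$ is graded commutative, $M'e\Hc_{>0}=0$. But $M'=M'eE$, so
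\[
M'\m e=M'e\Hc_{>0}=0.
\]
Thus $M'\m\ne M'$, and $M'$ is trivial. This is a contradiction.

\begin{stepb} $D$ has fgc.\end{stepb}
By Step 1, $E$ is finite over the central subalgebra $\Hc^{\rm ev}$. This subalgebra is finitely generated by the Artin--Tate lemma. The claim follows by d\'evissage.

\begin{stepb} $\Hc$ is Cohen--Macaulay.\end{stepb}
Let $Z\subset\Hc^{\rm ev}$ be a graded Noether normalization. Then $\Gamma$ agrees with local cohomology at $Z_{>0}$. Indeed, the stable Koszul complex of a module has torsion cohomology, and $\RHom_E(E_0,-)$ kills the corresponding \v Cech complex.

Let $f\in E_0$ be a primitive idempotent. The module $fE$ corresponds to a simple $D$-module. By \eqref{eq:two-sided}, $\Ext^p_E(E_0,fE)\neq0$ for exactly one $p$. So $\Gamma(fE)$ is concentrated in one degree, and $fE$ is Cohen--Macaulay over $Z$. Thus $fE$ is either free or torsion over $Z$. The same holds for $Ef$, since duality of $D$-modules gives $E\simeq E^{\rm op}$. As $eE$ is faithful over $Z$, it is free, and so is its summand $\Hc$.

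\begin{stepb} If $\operatorname{char}k\neq2$, then $\Hc$ is even.\end{stepb}
We argue as in the theory of homologically homogeneous rings, cf. \cite{SZ}. Suppose that $Ef$ is free over $Z$, and put $Q=\Hom_Z(Ef,Z)$. Then $\Ext_E^*(E_0,Q)=\Ext_Z^*(E_0f,Z)$ is one-dimensional. By \eqref{eq:two-sided}, so is $\Ext^*_E(Q,E_0)$. Hence the finitely generated graded module $Q$ is projective.

Let $F$ be the field of fractions of $Z$. We have shown that the finite-dimensional algebra $E\otimes_ZF$ is self-injective. It has finite global dimension, so it is semisimple, and so is its corner $\Hc\otimes_ZF$. An odd element of this corner generates an ideal of square zero, so it vanishes. Finally, $\Hc$ embeds in $\Hc\otimes_ZF$ by Step 3. \qed

\section{Drinfeld doubles of pointed Hopf algebras}\label{sec:doubles}

Let $G$ be a finite group and $\Cc$ the semisimple braided category of finite-dimensional Yetter--Drinfeld modules over $\C G$. The letters $\lambda,\mu$ denote simple objects of $\Cc$. Braid groups act on the tensor powers of any object of $\Cc$ through finite groups. Indeed, the object is a summand of a multiple of the regular $D(\C G)$-module, whose braiding permutes a basis.

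Let $V\in\Cc$ be such that $B=\toba(V)$ is finite-dimensional, with top degree $\nu$. Put $D=D(B\#\C G)$.

\begin{theorem}\label{th:koszul}
The basic algebra of $D$ admits a Koszul grading.
\end{theorem}

\subsection{Graded modules}
Let $\Oc$ be the category of finite-dimensional graded $D$-modules. Its objects are the graded Yetter--Drinfeld modules over $B$ in $\Cc$; the action raises the degree and the coaction lowers it.

For $U\in\Cc$ we have the Verma module $\Delta(U,m)$ and the co-Verma module $\nabla(U,m)$, both with lowest component $U$ in degree $m$. The first is the free $B$-module on $U$ and the second is the cofree $B$-comodule on $U$. The simple objects of $\Oc$ are the images $L(\lambda,m)$ of $\Delta(\lambda,m)\to\nabla(\lambda,m)$, and $\Oc$ is a highest weight category \cite{BT,Va}. The projective cover $P(\lambda,m)$ lives in degrees between $m-\nu$ and $m+\nu$.

Fix $n\geq 0$. Let $\Qc_n$ be the Serre quotient of the category of modules in degrees $\geq0$ by those in degrees $>n$. It is a highest weight category with finite poset, indexed by the pairs $(\lambda,m)$ with $0\le m\le n$ \cite{CPS}. In particular:
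\begin{itemize}
\item its projectives have Verma flags;
\item both the $\Delta$'s and the $\nabla$'s generate its bounded derived category;
\item $\Ext^*(\Delta,\nabla)$ is one-dimensional, in degree $0$, for equal indices, and zero otherwise.
\end{itemize}

\subsection{Sheaves attached to modules}
Let $X_j=\Sym^j\C$ be the space of effective divisors of degree $j$. We write $0$ for the point $j\cdot[0]$ and $\delta_0$ for the skyscraper sheaf there. Let $Y_j\subset X_j$ consist of the divisors that avoid the origin. A $\Cc$-valued sheaf is a sum $\bigoplus_\lambda\lambda\otimes\mathcal G_\lambda$, where the $\mathcal G_\lambda$ are ordinary sheaves.

\begin{theorem}[{\cite[Theorems 3.3.1, 3.3.3]{KS}}]\label{th:KS}
To a connected graded bialgebra $A$ in $\Cc$ one attaches, functorially, $\Cc$-valued perverse sheaves $\Ec_j(A)$ on $X_j$, constructible for the stratification by multiplicities, with the following properties.
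\begin{enumerate}
\item[(i)] For disjoint discs $U_i\subset\C$, the restriction of $\Ec_{\sum j_i}(A)$ to $\prod_i\Sym^{j_i}U_i$ is identified with the braided tensor product of the $\Ec_{j_i}(A)$. These identifications are compatible with inclusions and isotopies of discs.
\item[(ii)] The stalk of $\Ec_j(A)$ at $0$ is the degree $j$ part of the reduced bar complex of $A$, with $A_j$ in degree $-1$. Dually, the costalk is given by the cobar complex.
\item[(iii)] $\Ec_j(\toba(V))$ is the intermediate extension of the local system $V^{\otimes j}$, twisted by the sign and placed in degree $-j$, from the reduced divisors.
\end{enumerate}
\end{theorem}

We also use the form of the construction \cite[\S4.2]{KS}. The sheaf $\Ec_j(A)$ is represented by a Cousin complex whose stalks are sums of tensor products $A_{k_1}\otimes\dots\otimes A_{k_s}$ with $\sum k_i=j$. Its structure maps are built from the product, the coproduct and the braiding.

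Fix $r>\max(n,\nu)$, and let $M\in\Oc$ live in degrees $\ge0$. The tensor algebra $T(M\langle r\rangle)$ is a Hopf algebra among Yetter--Drinfeld modules over $B$. Its bosonization $A(M)=T(M\langle r\rangle)\#B$ is a connected graded bialgebra in $\Cc$, which retracts onto $B$. In degrees $<2r$ it equals $B\oplus(M\langle r\rangle\otimes B)$.

For $0\le j\le n$, consider the kernel of $\Ec_{r+j}(A(M))\to\Ec_{r+j}(B)$. It is the part of the Cousin complex in which exactly one tensor factor has degree $\ge r$. So it is exact in $M$, and it is supported on the divisors $r[z]+x$ with $z\in\C$ and $x\in X_j$. Restrict it to $z=0$ and shift by $[-1]$. By translation invariance, we get a perverse sheaf $F_j(M)$ on $X_j$.

Subtracting $r$ from the distinguished multiplicity identifies the Cousin complexes obtained for different $r$. Hence $F_j$ does not depend on $r$, and
\begin{equation}\label{eq:shift}
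F_j(M\langle1\rangle)\simeq u_*F_{j-1}(M),\qquad u(x)=x+[0].
\end{equation}
The part of the bar complex of $A(M)$ that is linear in $M$ is the two-sided bar complex of the $B$-bimodule $M\otimes B$, and dually. So, for $i_0:\{0\}\to X_j$,
\begin{equation}\label{eq:stalks}
H^{-i}(i_0^*F_j(M))=\Tor^B_i(\uno,M)_j,\qquad H^{i}(i_0^!F_j(M))=\Cotor_B^i(\uno,M)_j.
\end{equation}

Put $\Ic_a(U)=F_a(\Delta(U,0))|_{Y_a}$. By Theorem \ref{th:KS} (i) and (iii), this is the intermediate extension of a local system with fibre $V^{\otimes a}\otimes U$ and finite monodromy. For a $\Cc$-valued sheaf $\mathcal G$, put $\Ic_a(\mathcal G)=\bigoplus_\lambda\Ic_a(\lambda)\boxtimes\mathcal G_\lambda$. Let $\add$ denote addition of divisors. For $a\ge1$, Theorem \ref{th:KS} (i) gives isomorphisms
\begin{equation}\label{eq:phi}
\varphi_{a,b}:\add^*F_{a+b}(M)\xrightarrow{\ \sim\ }\Ic_a(F_b(M))\quad\text{near }Y_a\times\{0\}\subset Y_a\times X_b.
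\end{equation}
Taking $M=\Delta(U,0)$ and restricting to $Y_a\times Y_{a'}$, we get
\[
\psi_{a,a'}(U):\add^*\Ic_{a+a'}(U)\xrightarrow{\ \sim\ }\Ic_a(\Ic_{a'}(U)).
\]
Compatibility with inclusions of discs says that
\begin{equation}\label{eq:assoc}
\Ic_a(\varphi_{a',b})\circ\varphi_{a,a'+b}=\psi_{a,a'}(F_b)\circ\varphi_{a+a',b}
\end{equation}
at the points $(x,x',0)\in Y_a\times Y_{a'}\times X_b$ with $(x,x')$ near $Y_a\times\{0\}$.

By \eqref{eq:stalks} and \eqref{eq:phi}, the sheaves $F_j(\Delta(\lambda,m))$ and $F_j(\nabla(\lambda,m))$ vanish for $j<m$. For $j\ge m$ they are the $!$-extension and the $*$-extension of $\Ic_{j-m}(\lambda)$ from $m[0]+Y_{j-m}$. Hence $F_j(L(\lambda,m))$ is the intermediate extension.

Fix an isomorphism $\C\simeq\Qb_\ell$. The comparison functor from \'etale constructible complexes over $\Qb$ to complexes in the classical topology is fully faithful and commutes with the six operations \cite[\S6.1]{BBD}. The $F_j(M)$ are extensions of intermediate extensions of local systems with finite monodromy, so they lie in its image.

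Let $\Fc_n$ be the category of families $(F_j)_{0\le j\le n}$ of \'etale $\Cc$-valued perverse sheaves on the $X_j$, equipped with germs of isomorphisms \eqref{eq:phi} that satisfy \eqref{eq:assoc}. It is abelian, with termwise kernels and cokernels. We have constructed an exact functor $\Phi:\Qc_n\to\Fc_n$.

\begin{lemma}\label{lem:comparison}
\begin{enumerate}
\item[(a)] For $F\in\Fc_n$ we have
\begin{align*}
\Hom(\Phi\Delta(\lambda,m),F)&=\Hom(\lambda\otimes\delta_0,F_m),\\
\Hom(F,\Phi\nabla(\lambda,m))&=\Hom(F_m,\lambda\otimes\delta_0).
\end{align*}
\item[(b)] For $M\in\Qc_n$, the functor $F_m$ induces isomorphisms
\begin{align*}
\Ext^i(\Delta(\lambda,m),M)&\simeq\Hom(\lambda\otimes\delta_0,F_m(M)[i]),\\
\Ext^i(M,\nabla(\lambda,m))&\simeq\Hom(F_m(M),\lambda\otimes\delta_0[i]).
\end{align*}
\item[(c)] $\Phi$ is fully faithful, and its image is closed under extensions.
\end{enumerate}
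\end{lemma}

\begin{proof}
(a) Let $F',F\in\Fc_n$, and let $f_b:F'_b\to F_b$, for $b<j$, be compatible with the $\varphi$'s. We claim that over $X_j\setminus\{0\}$ there is a unique compatible morphism $F'_j\to F_j$.

Every point of $X_j\setminus\{0\}$ has the form $x+b[0]$ with $x\in Y_a$ and $a\geq1$, and $\add$ is a local isomorphism at $(x,0)$. So $\varphi_{a,b}$ and $\Ic_a(f_b)$ prescribe a germ of morphism there. By \eqref{eq:assoc}, this germ agrees with those prescribed at nearby points. Morphisms of perverse sheaves glue, and the claim follows.

Take $F'=\Phi\Delta(\lambda,m)$. Then $F'_j=0$ for $j<m$, and $F'_m=\lambda\otimes\delta_0$. For $j>m$, the stalk of $F'_j$ at $0$ vanishes, so a morphism from $F'_j$ over $X_j\setminus\{0\}$ extends uniquely to $X_j$. The first formula follows by induction on $j$. The second is dual.

(b) The first map is bijective for $M=\nabla(\mu,m')$. Indeed, both sides vanish if $m'\ne m$, and both equal $\Hom_\Cc(\lambda,\mu)$ in degree $0$ if $m'=m$. So it is bijective for all $M$. The second statement is dual.

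(c) Write $\Delta=\Delta(\lambda,m)$. The first bijection in (b) factors as
\[
\Ext^i(\Delta,M)\to\Ext^i_{\Fc_n}(\Phi\Delta,\Phi M)\to\Hom(\lambda\otimes\delta_0,F_m(M)[i]).
\]
By (a), the second arrow is injective for $i\le1$. Thus the first is bijective for $i\leq1$ and injective for $i=2$. By the five lemma, $\Phi$ is bijective on $\Hom(P,M)$ and on $\Ext^1(P,M)$ whenever $P$ has a Verma flag, in particular when $P$ is projective. Projective presentations now show that $\Phi$ is bijective on all $\Hom$ and $\Ext^1$ groups.
\end{proof}

\subsection{The Frobenius}

\begin{prop}\label{prop:frobenius}
There are a number $q>1$, an autoequivalence $\sigma$ of $\Qc_n$ commuting with $\langle1\rangle$, and isomorphisms $\sigma L\simeq L$ for all simple $L$, such that the eigenvalues of $\sigma$ on $\Ext^i(L,L')$ have modulus $q^{i/2}$.
\end{prop}

\begin{proof}
\begin{stepc} Construction of $\sigma$.\end{stepc}
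The finitely many local systems underlying the $\Ic_a(\lambda)$, for $a\le n$, become constant on finite \'etale Galois covers. These covers and their deck transformations are defined over a number field $k_0$. This yields isomorphisms
\[
\alpha:\sigma^*\Ic_a(\lambda)\simeq\Ic_a(\lambda),\qquad \sigma\in\operatorname{Gal}(\Qb/k_0).
\]
Each $\psi_{a,a'}(\lambda)$ is determined by its restriction to reduced divisors. There it is a section of a sheaf obtained, by inverse images and underived direct images, from a local system with finite arithmetic monodromy. The Galois group acts on such sections through a finite quotient. After enlarging $k_0$, the $\alpha$'s are therefore compatible with the $\psi$'s.

Let $\sigma$ be a geometric Frobenius element at a prime of $k_0$ with residue field $\mathbb F_q$. We choose the prime so that the finitely many intermediate extensions, stalks and cohomology groups used below commute with specialization \cite[\S6.1]{BBD}. Multiply $\alpha$ on $\Ic_a$ by $q^{-a/2}$. This keeps the compatibility with $\psi$ and makes $\Ic_a(\lambda)$ pure of weight $0$.

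The definition of $\Fc_n$ involves only the six operations. Indeed, $\varphi_{a,b}$ is a section over $Y_a\times\{0\}$ of a sheaf of homomorphisms. Likewise, \eqref{eq:assoc} is an equality of sections of the sheaf obtained from a sheaf of homomorphisms by restricting to $Y_a\times Y_{a'}\times\{0\}$, pushing forward to $Y_a\times X_{a'}$, and restricting to $Y_a\times\{0\}$. Hence $\sigma^*$ and $\alpha$ define an autoequivalence $\sigma$ of $\Fc_n$. It commutes with $u_*$.

By Lemma \ref{lem:comparison} (a), the identification $\sigma^*\delta_0=\delta_0$ gives isomorphisms $\sigma\Phi\Delta\simeq\Phi\Delta$ and $\sigma\Phi\nabla\simeq\Phi\nabla$. They are compatible with the maps $\Delta\to\nabla$, so $\sigma\Phi L\simeq\Phi L$. By Lemma \ref{lem:comparison} (c), $\sigma$ induces an autoequivalence of $\Qc_n$. It commutes with $\langle 1\rangle$ by \eqref{eq:shift}.

\begin{stepc} $\Ext^i(\Delta,L)$ and $\Ext^i(L,\nabla)$ are pure of weight $i$.\end{stepc}
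The Frobenius structure induced on $F_j(L(\lambda,m))$ extends that of $\Ic_{j-m}(\lambda)$. So this sheaf is pure of weight $0$ \cite[5.3.2]{BBD}. Its stalk at $0$ has weights $\le i$ in degree $i$, and its global cohomology has weights $\geq i$ \cite[5.1.14]{BBD}.

These two groups coincide, since scaling contracts $X_j$ to $0$ and preserves the stratification. Thus the stalk is pure, and by duality so is the costalk. Now apply Lemma \ref{lem:comparison} (b).

\begin{stepc} $\Ext^i(L,L')$ is pure of weight $i$.\end{stepc}
A projective $P$ has a functorial filtration, indexed by $m$, with layers
\[
\bigoplus_\lambda\Delta(\lambda,m)\otimes\Hom(P,\nabla(\lambda,m))^*.
\]
Take a projective resolution $P_\bullet$ of $L$ and an injective resolution $I^\bullet$ of $L'$, and lift the isomorphisms of Step 1 to them. Then $\Hom(P_\bullet,I^\bullet)$ has a $\sigma$-stable filtration whose layers have cohomology
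\[
\bigoplus_\lambda\Ext^*(L,\nabla(\lambda,m))\otimes\Ext^*(\Delta(\lambda,m),L').
\]
The claim follows from Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:koszul}]
Let $\Lambda$ be a basic algebra with radical $J$. Suppose that an automorphism of $\Lambda$ is trivial on $\Lambda/J$ and has eigenvalues of modulus $q^{-1/2}$ on $J/J^2$. Then the sums of the generalized eigenspaces for eigenvalues of modulus $q^{-i/2}$ form a grading of $\Lambda$, generated in degree $1$ over a semisimple degree $0$.

Apply this to the basic algebra of $\Qc_n$. By Proposition \ref{prop:frobenius}, its $\Ext^i$ between simple modules is concentrated in internal degree $i$. So the algebra is Koszul, and the Yoneda algebra of $\Qc_n$ is generated by $\Ext^1$.

Fix $i$. The first $i+2$ terms of a minimal projective resolution of $L(\lambda,m)$ in $\Oc$ live in degrees within $(i+2)\nu$ of $m$. After shifting $m$ and enlarging $n$, the groups $\Ext^{\le i}$ out of $L(\lambda,m)$, and the Yoneda products leading to them, can therefore be computed in $\Qc_n$. So the Yoneda algebra of $\Oc$, and hence that of $D$, is generated by $\Ext^1$.

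It remains to grade the basic algebra of $D$. Up to passing to the opposite algebra, it is
\[
\Lambda=\bigoplus_{|c|\le\nu}\Hom_\Oc(P,P\langle c\rangle),\qquad P=\bigoplus_\lambda P(\lambda,\nu).
\]
Take $n\ge4\nu$. The morphisms among the $P\langle c\rangle$ with $0\le c\le2\nu$ are the same in $\Oc$ and in $\Qc_n$, and up to shift they determine the product of $\Lambda$. Lift the chosen isomorphisms on the top of $P$ to an isomorphism $\sigma P\simeq P$. Since $\sigma$ commutes with $\langle1\rangle$, we obtain an automorphism of $\Lambda$. It is trivial on $\Lambda/J$, and its action on $J/J^2$ is dual to the action on $\Ext^1$.

Hence $\Lambda$ has a grading generated in degree $1$. Since its Yoneda algebra is generated by $\Ext^1$, it is Koszul.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
We first remove the assumption that the Hopf algebra comes from a Nichols algebra.

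\begin{lemma}\label{lem:char0}
Let $H$ be a finite-dimensional Hopf algebra over a field of characteristic $0$ that becomes pointed over the algebraic closure. Then $D(H)$ is of type E.
\end{lemma}

\begin{proof}
By Remark \ref{rem:typeE}, we may assume that the field is $\C$.

Let $H'$ be a Hopf algebra with a finite Hopf filtration. The Rees construction gives a Hopf algebra over $\C[t]$, with fibre $\operatorname{gr}H'$ at $t=0$ and fibre $H'$ at every other closed point. Apply Lemma \ref{lem:open} to its double. We find that $D(H')$ is of type E whenever $D(\operatorname{gr}H')$ is.

The coradical filtration degenerates $H$ to a bosonization $\mathcal R\#\C G$, where $\mathcal R$ is connected graded and has space of primitives $\mathcal R_1$. If $\mathcal R_1$ does not generate $\mathcal R$, filter by the powers of the ideal $\mathcal R_{>0}\#\C G$. We obtain $\mathcal R'\#\C G$, where $\mathcal R'$ is generated in degree one and $\dim\mathcal R'_1>\dim\mathcal R_1$. If $\mathcal R'$ is not a Nichols algebra, its coradical filtration enlarges the degree one component again.

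After finitely many steps we reach $\toba(V)\#\C G$ for some $V$. Its double is of type E by Theorems \ref{th:koszul} and \ref{th:criterion}.
\end{proof}

Hopf algebra structures on a free module of rank $d$ are parametrized by an affine scheme of finite type over $\Z$. A geometric fibre is pointed if and only if the commutator ideal of its dual algebra has zero $d$-th power. This condition defines a closed subscheme $\mathcal Y$, which carries a universal Hopf algebra $\mathcal H$.

Let $\mathcal Z\subset\mathcal Y$ be the set of points at which the fibre of $D(\mathcal H)$ is not of type E. It is closed by Lemma \ref{lem:open}, and it has no point of characteristic $0$ by Lemma \ref{lem:char0}. By Chevalley's theorem, its image in $\Spec\Z$ is a finite set of primes. Let $N$ be their product.

Now let $R$ and $H$ be as in the theorem. Each fibre of $H$ is obtained by field extension from the fibre of $\mathcal H$ at a point outside $\mathcal Z$. So all fibres of $D(H)$ are of type E. Lemma \ref{lem:open} gives (b) and shows that $D(H)$ has fgc. Then (a) follows from Lemma \ref{lem:double}. \qed

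\end{document}
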